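\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand\div{\operatorname{div}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\Lap}{\Delta}
\newcommand{\pr}{\partial}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Sph}{\mathbf{S}}

\title[First stability eigenvalue of capillary hypersurfaces]{First stability eigenvalue of capillary minimal hypersurfaces in hemispheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Simons-type eigenvalue estimate for capillary minimal hypersurfaces that holds at every contact angle. Namely, a capillary minimal hypersurface in the hemisphere $\Sph^4_+$ either is totally geodesic or has first stability eigenvalue below $-4$. It follows that stable regular capillary cones in $\R^5_+$ are flat, that energy-minimising liquid drops in $\R^5$ are smooth, and that in $\R^N$ their singular set has dimension at most $N-6$. These conclusions were previously known only under restrictions on the angle or on the sign of the boundary mean curvature.
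\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

A hypersurface in a domain $\Omega\subset\R^N$ is called capillary if it meets $\pr\Omega$ at a constant angle $\theta\in(0,\pi)$. The basic example is the free surface of a liquid drop. Here a \textit{drop} is a set $E\subset\Omega$ that minimises the Gauss free energy
\begin{equation}
\label{eq:gauss}
\mathcal{H}^{N-1}(\pr^*E\cap\Omega)-\cos\theta\,\mathcal{H}^{N-1}(\pr^*E\cap\pr\Omega)+\int_E g
\end{equation}
among sets of the same volume, where $\Omega$ is smooth and bounded and $g$ is a smooth potential on $\overline\Omega$. Interior singularities of the free surface $\Sigma=\overline{\pr^*E\cap\Omega}$ have dimension at most $N-8$. Singularities on $\pr\Omega$ are modelled on capillary minimal cones in a half-space, and are much less well understood.

The interior bound comes from an eigenvalue estimate. The cone over a closed minimal hypersurface $M^n\subset\Sph^{n+1}$ is stable exactly when the first stability eigenvalue of $M$ satisfies $\lambda_1(M)\geq-\frac{(n+1)^2}{4}$. Simons \cite{simons} proved that $\lambda_1(M)\leq-2n$ unless $M$ is totally geodesic, and Zhu \cite{zhu} extended this estimate to singular $M$. Both proofs use the length $|A|$ of the second fundamental form as a test function. For a capillary hypersurface with $\theta\neq\frac\pi2$, this test function produces a boundary integral which is cubic in $A$ and has no sign.

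Taylor \cite{taylor} showed that drops in $\R^3$ are smooth, and De Philippis and Maggi \cite{DPM} established partial boundary regularity in all dimensions. Chodosh, Edelen and Li \cite{CEL} proved that minimising capillary cones in $\R^4_+$ are flat, so that $\dim\sing\Sigma\leq N-5$. To our knowledge this has remained the best bound valid for all angles.

In the next case $\R^5_+$, flatness is proved in \cite{CEL} for $\theta$ sufficiently close to $0$, $\frac\pi2$ or $\pi$. The small-angle result is obtained by compactness from the theorem of Jerison and Savin \cite{JS} on the one-phase Bernoulli problem (see \cite{openai} for recent progress on that limiting problem). Pacati, Tortone and Velichkov \cite{PTV} proved flatness in $\R^5_+$ when the mean curvature of the boundary of the cone does not change sign. Wang and Zhang \cite{WZ} have classified stable cones under conditions on the angle and the dimension. In the other direction, Firester, Tsiamis and Wang \cite{FTW} constructed singular minimising capillary cones in $\R^8_+$.

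In this note we settle the case of $\R^5_+$ with no additional hypothesis:

\begin{theorem}
\label{thm:mainintro}
Let $M^3$ be a capillary minimal hypersurface in $\Sph^4_+$, with any contact angle $\theta\in(0,\pi)$. If $M$ is not totally geodesic, then $\lambda_1(M)<-4$.

Consequently, every stable regular capillary minimal cone in $\R^5_+$ is flat.
\end{theorem}

Precise definitions are given in Section \ref{sec:notation}. We do not require $M$ to be embedded, nor the cone to be minimising. Dimension reduction then gives:

\begin{corollary}
\label{cor:regularity}
Let $\Sigma$ be the free surface of a drop in $\Omega\subset\R^N$, with any contact angle $\theta\in(0,\pi)$. Then $\sing\Sigma$ is empty if $N\leq5$, is finite if $N=6$, and has Hausdorff dimension at most $N-6$ in general.
\end{corollary}

The main new ingredient is an eigenvalue estimate, valid in every dimension, for hypersurfaces that are somewhere steeper than they are at the boundary. Let $e$ be the pole of the hemisphere, and choose the unit normal $\nu$ so that $\langle\nu,e\rangle=\cos\theta\geq0$ on $\pr M$.

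\begin{theorem}
\label{thm:tiltintro}
Let $M^n$ be a capillary minimal hypersurface in $\Sph^{n+1}_+$ with contact angle $\theta\in(0,\frac\pi2)$. Then either $\langle\nu,e\rangle\geq\cos\theta$ on all of $M$, or
\begin{equation}
\lambda_1(M)<-n(1+\cos\theta).
\end{equation}
\end{theorem}

Note that this bound tends to Simons' value $-2n$ as $\theta\to0$. We follow the strategy of \cite{simons,zhu}, which is to insert a geometric subsolution of the Jacobi operator into the Rayleigh quotient. For Theorem \ref{thm:tiltintro} the place of $|A|$ is taken by
\begin{equation}
\label{eq:testintro}
f=\frac{(\cos\theta-\langle\nu,e\rangle)_+^{1+\cos\theta}}{\langle x,e\rangle^{\cos\theta}}.
\end{equation}
This function obeys an inequality of the same form as Simons' inequality, but it vanishes on $\pr M$, so no boundary integral appears. Quotients of a subsolution by a positive solution have been used in other Bernstein problems, for instance by Ecker and Huisken \cite{EH}.

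When $n=3$ and $\cos\theta\geq\frac13$, Theorem \ref{thm:tiltintro} shows that stability forces the sign condition assumed in \cite{PTV}. As in that paper, the curvature function of Jerison and Savin then finishes the argument. When $\cos\theta\leq\frac13$ we test with $|A|^{1/2}$ and absorb the boundary integral by a trace inequality; related absorption arguments appear in \cite{LZZ,LLX}. We give complete proofs of both steps, since it is essential that the two ranges of angles meet.

The interior bound $N-8$ would hold up to the boundary if minimising capillary cones were also flat in $\R^6_+$ and $\R^7_+$. We do not prove this. In those dimensions Theorem \ref{thm:tiltintro} does show that a stable regular cone is locally a graph of slope at most $\tan\theta$, provided that $\cos\theta\geq\frac9{16}$ or $\cos\theta\geq\frac45$ respectively.

The paper is arranged as follows. Section \ref{sec:prelims} fixes conventions and recalls the regularity theory. Section \ref{sec:boundary} contains the boundary identities and the trace inequality. In Section \ref{sec:intest} we derive an integral estimate for curvature test functions, and in Section \ref{sec:stabeig} we prove the results stated above.

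\section{Preliminaries}
\label{sec:prelims}

\subsection{Notation and background}
\label{sec:notation}

\subsubsection{Capillary hypersurfaces}

Fix a unit vector $e\in\R^{n+2}$. We write $\R^{n+2}_+=\{\langle x,e\rangle\geq0\}$ and $\Sph^{n+1}_+=\Sph^{n+1}\cap\R^{n+2}_+$.

By a \textit{capillary minimal hypersurface} with contact angle $\theta\in(0,\pi)$ we mean a minimal immersion $x:M^n\to\Sph^{n+1}_+$ with a global unit normal $\nu$, such that the functions
\begin{equation}
z=\langle x,e\rangle,\qquad v=\langle\nu,e\rangle
\end{equation}
satisfy $z=0$ and $v=\cos\theta$ on $\pr M$. We always take $M$ to be compact and connected with nonempty boundary, and $x$ to be smooth up to the boundary. Reversing $\nu$ replaces $\theta$ by $\pi-\theta$, so \textit{from now on we assume that $\theta\in(0,\frac\pi2]$}.

We denote by $\nabla$ and $\Lap=\div\nabla$ the connection and Laplacian of $M$. The second fundamental form is $A(X,Y)=\langle D_X\nu,Y\rangle$, where $D$ is the Euclidean connection, and we also regard $A$ as an endomorphism. Decomposing $e=\nabla z+zx+v\nu$ and differentiating gives
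\begin{equation}
\label{eq:first}
|\nabla z|^2=1-z^2-v^2,\qquad \nabla v=A\nabla z,\qquad \nabla^2z=-z\,\mathrm{Id}-vA.
\end{equation}
By minimality and the Codazzi equation it follows that
\begin{equation}
\label{eq:second}
\Lap z=-nz,\qquad \Lap v=-|A|^2v.
\end{equation}
We will also use Simons' identity \cite{simons},
\begin{equation}
\label{eq:simons}
\Lap A=(n-|A|^2)A,
\end{equation}
and the fact that $M$ is real analytic in its interior.

Let $\eta$ be the outward conormal of $\pr M$, and set $\kappa=A(\eta,\eta)$. Since $z\geq0$, we see from (\ref{eq:first}) that
\begin{equation}
\label{eq:bdry}
\nabla z=-\sin\theta\,\eta,\qquad \pr_\eta v=-\kappa\sin\theta\qquad\text{on }\pr M.
\end{equation}
The strong maximum principle gives $z>0$ in the interior. Thus $z$ is a smooth defining function for $\pr M$.

\subsubsection{Stability eigenvalues}

For Lipschitz functions $f$ on $M$, define
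\begin{equation}
\label{eq:Q}
Q(f)=\int_M\left(|\nabla f|^2-|A|^2f^2\right)-\cot\theta\int_{\pr M}\kappa f^2.
\end{equation}
The second variation of the capillary energy of $M$ is $Q(f)-n\int_Mf^2$ (see \cite{RS}), and it does not depend on the choice of $\nu$. The first stability eigenvalue is therefore
\begin{equation}
\label{eq:eigdefn}
\lambda_1(M)=\inf_{f\not\equiv0}\frac{Q(f)}{\int_Mf^2}-n.
\end{equation}

A \textit{regular capillary minimal cone} in $\R^{n+2}_+$ is the cone $C(M)$ over such an $M$. It is \textit{stable} if its second variation is nonnegative on functions with compact support away from the vertex. On a product $\phi(r)f(x)$ this second variation equals
\begin{equation}
Q(f)\int_0^\infty\phi^2r^{n-2}\,dr+\int_Mf^2\int_0^\infty(\phi')^2r^n\,dr.
\end{equation}
The sharp constant in Hardy's inequality between the two radial integrals is $\frac{(n-1)^2}{4}$. Hence if $C(M)$ is stable, then
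\begin{equation}
\label{eq:conestable}
\lambda_1(M)\geq-n-\frac{(n-1)^2}{4}=-\frac{(n+1)^2}{4}.
\end{equation}

\subsection{Regularity theory}

A point of the free surface $\Sigma$ is regular if, near that point, $\Sigma$ is a smooth hypersurface whose boundary (if any) lies in $\pr\Omega$, with contact angle $\theta$. The remaining points form the closed set $\sing\Sigma$. A \textit{minimising cone} is a dilation-invariant subset of a half-space that minimises (\ref{eq:gauss}), with $g=0$ and no volume constraint, under compactly supported perturbations.

We use the following standard form of Federer's dimension reduction. It rests on the monotonicity formula and on the compactness and $\epsilon$-regularity theorems of \cite{DPM}; see \cite{CEL}.

\begin{proposition}[\cite{DPM,CEL}]
\label{prop:reduction}
Fix $\theta$ and $3\leq k\leq7$. Suppose that for $3\leq j\leq k$, whenever the free surface of a minimising cone in $\R^j_+$ is nonempty and regular away from the origin, it is a half-hyperplane. Then for any drop in $\Omega\subset\R^N$ with contact angle $\theta$, the set $\sing\Sigma$ is empty if $N\leq k$, is discrete if $N=k+1$, and has Hausdorff dimension at most $N-k-1$ in general.
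\end{proposition}

By \cite{taylor,CEL}, the hypothesis holds with $k=4$ for every $\theta$.

\section{Integration on the boundary}
\label{sec:boundary}

Here we compute the conormal derivative of $A$, and show how to convert certain boundary integrals into interior ones.

\subsection{Boundary identities}

The next lemma is well known (compare \cite{LZZ,PTV}). We include the proof in order to fix the signs.

\begin{lemma}
\label{lem:bdryA}
At each point of $\pr M$ the conormal $\eta$ is a principal direction. Let $\tau_1,\dots,\tau_{n-1}$ be orthonormal principal directions tangent to $\pr M$, with principal curvatures $\kappa_1,\dots,\kappa_{n-1}$. Then
\begin{equation}
\label{eq:bdryA}
(\nabla_\eta A)(\tau_i,\tau_i)=\cot\theta\,\kappa_i(\kappa-\kappa_i),\qquad(\nabla_\eta A)(\eta,\eta)=\cot\theta\,|A|^2.
\end{equation}
\end{lemma}
\begin{proof}
Let $\tau$ be a vector field tangent to $\pr M$. As $v$ is constant on $\pr M$, (\ref{eq:first}) and (\ref{eq:bdry}) give $A(\eta,\tau)=0$. Differentiating $\nabla z=-\sin\theta\,\eta$ along $\tau$ and using (\ref{eq:first}) gives $\nabla_\tau\eta=\cot\theta\,A\tau$. Now differentiate $A(\eta,\tau)=0$ along $\tau$. By the Codazzi equation,
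\begin{equation}
\begin{split}
(\nabla_\eta A)(\tau,\tau)&=-A(\nabla_\tau\eta,\tau)-\kappa\langle\eta,\nabla_\tau\tau\rangle\\
&=\cot\theta\left(\kappa A(\tau,\tau)-|A\tau|^2\right).
\end{split}
\end{equation}
This is the first identity. The second follows because $\nabla_\eta A$ is trace-free and $\sum_i\kappa_i=-\kappa$.
\end{proof}

\subsection{A trace inequality}

The following is an instance of Kato's inequality up to the boundary \cite{BP}. It controls $|\kappa|$ without any derivative of $A$ on the right hand side.

\begin{lemma}
\label{lem:trace}
For any smooth function $\varphi\geq0$ on $M$ we have
\begin{equation}
\sin\theta\int_{\pr M}|\kappa|\varphi\leq\int_M\left(|v||A|^2\varphi+|\nabla v||\nabla\varphi|\right).
\end{equation}
\end{lemma}
\begin{proof}
Set $u=v-\cos\theta$, which vanishes on $\pr M$. If $\delta>0$ is a regular value of $u$, then $\{u\geq\delta\}$ is a smooth compact domain in the interior of $M$, so
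\begin{equation}
\int_{\{u=\delta\}}\varphi|\nabla u|=-\int_{\{u>\delta\}}\div(\varphi\nabla u)\leq\int_{\{u>0\}}|\div(\varphi\nabla u)|.
\end{equation}
Consider a relatively compact open subset of $\pr M\cap\{\pr_\eta u<0\}$. By the implicit function theorem, for small $\delta$ the level set $\{u=\delta\}$ contains a graph over this subset, and the graph converges to it in $C^1$ as $\delta\to0$. Letting $\delta\to0$ through regular values and then exhausting, we obtain
\begin{equation}
\int_{\pr M\cap\{\pr_\eta u<0\}}\varphi|\pr_\eta u|\leq\int_{\{u>0\}}|\div(\varphi\nabla u)|.
\end{equation}
Adding the same inequality for $-u$ gives $\int_{\pr M}\varphi|\pr_\eta v|\leq\int_M|\div(\varphi\nabla v)|$. The lemma now follows from (\ref{eq:second}) and (\ref{eq:bdry}).
\end{proof}

\section{Integral estimates for curvature test functions}
\label{sec:intest}

In this section $n=3$, and $M$ is not totally geodesic. Let $A_+$ be the endomorphism obtained from $A$ by replacing its negative eigenvalues by zero. For $a\in\{0,3\}$ we define
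\begin{equation}
\label{eq:w}
B=A+aA_+,\qquad w^2=\langle A,B\rangle=|A|^2+a|A_+|^2.
\end{equation}
Thus $w=|A|$ when $a=0$, while for $a=3$ we get the function introduced by Jerison and Savin \cite{JS}.

The quantity $|A_+|^2$ is the squared distance from $A$ to the convex cone of negative semidefinite matrices. It is therefore a $C^{1,1}$ function of $A$, with gradient $2A_+$. Hence $w^2\in C^{1,1}(M)$ and $\frac12\nabla w^2=\langle B,\nabla A\rangle$.

We first record the Simons inequality for $w$. The case $a=0$ is in \cite{SSY}, and the argument for $a=3$ is that of \cite{JS,PTV}.

\begin{lemma}
\label{lem:simonsw}
Almost everywhere on $M$ we have
\begin{equation}
\label{eq:simonsw}
\frac12\Lap w^2\geq\frac53|\nabla w|^2+(3-|A|^2)w^2.
\end{equation}
\end{lemma}
\begin{proof}
By analyticity $A\neq0$ almost everywhere, and either $\det A\equiv0$ or $\det A\neq0$ almost everywhere. If $\det A\equiv0$, then the principal curvatures have the form $(s,0,-s)$, so $w$ is a constant multiple of $|A|$ and the claim reduces to the case $a=0$. We may therefore work at a point where $A\neq0$, and where also $\det A\neq0$ if $a=3$. Near such a point $B$ and $w$ are smooth, and by (\ref{eq:simons}),
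\begin{equation}
\label{eq:lapw}
\frac12\Lap w^2=\langle\nabla B,\nabla A\rangle+(3-|A|^2)w^2.
\end{equation}

Choose an orthonormal basis that diagonalises $A$ at this point, with eigenvalues $k_i$, and write $A_{ijl}=\nabla_lA_{ij}$. The eigenvalues of $B$ are $b_i=a_ik_i$, where $a_i=1+a$ if $k_i>0$ and $a_i=1$ otherwise. The usual formula for the derivative of a matrix function gives $\nabla_lB_{ij}=\gamma_{ij}A_{ijl}$, where
\begin{equation}
\gamma_{ij}=\frac{b_i-b_j}{k_i-k_j}\quad\text{if }k_i\neq k_j,\qquad\gamma_{ij}=a_i\quad\text{if }k_i=k_j.
\end{equation}
Each $\gamma_{ij}$ is positive, and $A_{ijl}$ is totally symmetric. Discarding the terms with three distinct indices, we get
\begin{equation}
\label{eq:kato}
\langle\nabla B,\nabla A\rangle\geq\sum_l\Big(\sum_ia_iA_{iil}^2+2\sum_{i\neq l}\gamma_{il}A_{iil}^2\Big).
\end{equation}

Fix $l$. Since $w\nabla_lw=\sum_ia_ik_iA_{iil}$ and $w^2=\sum_ia_ik_i^2$, the Cauchy--Schwarz inequality gives
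\begin{equation}
\label{eq:cs1}
|\nabla_lw|^2\leq\sum_ia_iA_{iil}^2.
\end{equation}
Because $\sum_iA_{iil}=0$, we may also write $w\nabla_lw=\sum_{i\neq l}\gamma_{il}(k_i-k_l)A_{iil}$. Moreover, as $\sum_ik_i=0$,
\begin{equation}
\sum_{i\neq l}\gamma_{il}(k_i-k_l)^2\leq\sum_{i<j}(b_i-b_j)(k_i-k_j)=3w^2.
\end{equation}
A second use of the Cauchy--Schwarz inequality now gives
\begin{equation}
\label{eq:cs2}
|\nabla_lw|^2\leq3\sum_{i\neq l}\gamma_{il}A_{iil}^2.
\end{equation}
By (\ref{eq:kato}), (\ref{eq:cs1}) and (\ref{eq:cs2}) we have $\langle\nabla B,\nabla A\rangle\geq\frac53|\nabla w|^2$, and (\ref{eq:lapw}) completes the proof.
\end{proof}

Fractional powers of $w$ need not be Lipschitz at the zeros of $A$, so we regularise. For $\epsilon>0$ set
\begin{equation}
w_\epsilon=\sqrt{w^2+\epsilon},\qquad\chi_\epsilon=\frac{w^2}{w_\epsilon^2}\in[0,1],\qquad X_\epsilon=\nabla\log w_\epsilon.
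\end{equation}
For each $\alpha>0$, dominated convergence gives
\begin{equation}
\label{eq:limits}
\lim_{\epsilon\to0}\int_Mw_\epsilon^{2\alpha}\chi_\epsilon=\lim_{\epsilon\to0}\int_Mw_\epsilon^{2\alpha}=\int_Mw^{2\alpha}>0.
\end{equation}

\begin{lemma}
\label{lem:intest}
Let $\alpha>0$ and $f=w_\epsilon^\alpha$. Then
\begin{equation}
\label{eq:intest}
\begin{split}
-Q(f)\geq{}&\int_Mf^2\left(3\alpha\chi_\epsilon+(1-\alpha)|A|^2+\alpha\left(\alpha-\tfrac13\right)|X_\epsilon|^2\right)\\
&+\int_{\pr M}f^2\left(\kappa\cot\theta-\alpha\frac{\langle B,\nabla_\eta A\rangle}{w_\epsilon^2}\right).
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
We have $\Lap w_\epsilon^2=\Lap w^2$ and $|\nabla w_\epsilon|\leq|\nabla w|$. So Lemma \ref{lem:simonsw} gives $w_\epsilon\Lap w_\epsilon\geq\frac23|\nabla w_\epsilon|^2+(3-|A|^2)w^2$, and hence
\begin{equation}
f\Lap f\geq\alpha f^2\left(\left(\alpha-\tfrac13\right)|X_\epsilon|^2+3\chi_\epsilon-|A|^2\right)
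\end{equation}
almost everywhere. Since $f\in C^{1,1}(M)$, we may integrate by parts to get
\begin{equation}
-Q(f)=\int_M\left(f\Lap f+|A|^2f^2\right)+\int_{\pr M}\left(\kappa\cot\theta\,f^2-f\pr_\eta f\right).
\end{equation}
It remains to observe that $f\pr_\eta f=\alpha f^2w_\epsilon^{-2}\langle B,\nabla_\eta A\rangle$.
\end{proof}

\section{First stability eigenvalue}
\label{sec:stabeig}

We now apply three test functions in turn. The first is (\ref{eq:testintro}), for which the dimension $n$ is arbitrary.

\begin{proof}[Proof of Theorem \ref{thm:tiltintro}]
Write $q=\cos\theta\in(0,1)$, and suppose that the open set $U=\{v<q\}$ is nonempty. Note that $U$ does not meet $\pr M$.

Since $q-v$ vanishes on $\pr M$ and $z$ is a defining function, the quotient $h=(q-v)/z$ extends smoothly to all of $M$. Set
\begin{equation}
f=z\,h_+^{1+q}.
\end{equation}
Then $f\in C^1(M)$ and $f^2\in C^2(M)$. Also $f$ vanishes on $\pr M$, and $\{f>0\}=U$.

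On $U$ we have $\log f=(1+q)\log(q-v)-q\log z$. Using the identity $\frac{\Lap f}{f}=\Lap\log f+|\nabla\log f|^2$, we find that
\begin{equation}
\frac{\Lap f}{f}=(1+q)\frac{\Lap(q-v)}{q-v}-q\frac{\Lap z}{z}+q(1+q)\left|\frac{\nabla(q-v)}{q-v}-\frac{\nabla z}{z}\right|^2.
\end{equation}
By (\ref{eq:second}) we have $\Lap(q-v)=|A|^2v$ and $\Lap z=-nz$. Since $(1+q)v+(q-v)=q(1+v)$, this gives
\begin{equation}
\label{eq:key}
\frac{\Lap f+|A|^2f}{f}=nq+q\,\frac{1+v}{q-v}\,|A|^2+q(1+q)|\nabla\log h|^2\qquad\text{on }U.
\end{equation}
The last two terms are nonnegative, because $-1\leq v<q$ on $U$.

We claim that $(1+v)|A|^2$ does not vanish identically on $U$. Suppose that it does. By (\ref{eq:first}), $\nabla z=0$ wherever $v=-1$, so $\nabla v=A\nabla z=0$ throughout $U$. The Lipschitz function $(q-v)_+$ is then constant on the connected manifold $M$. It vanishes on $\pr M$, which contradicts $U\neq\emptyset$.

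At interior points outside $U$ we have $h\leq0$, so both $\nabla f$ and $\Lap f^2$ vanish there. As $\pr_\eta f^2=0$ on $\pr M$, the divergence theorem gives
\begin{equation}
0=\frac12\int_M\Lap f^2=\int_Uf\Lap f+\int_M|\nabla f|^2.
\end{equation}
Combining this with (\ref{eq:key}) and the claim, we conclude that
\begin{equation}
-Q(f)=\int_Uf\left(\Lap f+|A|^2f\right)>nq\int_Mf^2.
\end{equation}
By (\ref{eq:eigdefn}), this means that $\lambda_1(M)<-n(1+q)$.
\end{proof}

The second test function handles the case in which $\kappa$ has the favourable sign. This is the argument of \cite{JS}, which was carried over to capillary cones in \cite{PTV}.

\begin{lemma}
\label{lem:signed}
Let $n=3$. Suppose that $M$ is not totally geodesic and that $\kappa\geq0$ on $\pr M$. Then $\lambda_1(M)<-4$.
\end{lemma}
\begin{proof}
Take $a=3$ in (\ref{eq:w}). We first check that on $\pr M$,
\begin{equation}
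\label{eq:JS}
\langle B,\nabla_\eta A\rangle\leq3\kappa w^2\cot\theta.
\end{equation}
Let $b_1,b_2$ be the eigenvalues of $B$ corresponding to $\kappa_1\geq\kappa_2$. By Lemma \ref{lem:bdryA} we have $\langle B,\nabla_\eta A\rangle=P\cot\theta$, where
\begin{equation}
P=4\kappa|A|^2+\sum_{i=1}^2b_i\kappa_i(\kappa-\kappa_i).
\end{equation}
Since $\kappa_1+\kappa_2=-\kappa\leq0$, we may write $\kappa_2=-s$ with $s\geq0$.

Suppose first that $\kappa_1=-p\leq0$. Then $p+s=\kappa$ and $w^2\geq4\kappa^2$, so
\begin{equation}
P=4\kappa^3+5\kappa(p^2+s^2)+p^3+s^3\leq10\kappa^3\leq3\kappa w^2.
\end{equation}
Suppose instead that $\kappa_1=p>0$. Then $s=\kappa+p$ and $w^2=4\kappa^2+4p^2+s^2$, while $P=4\kappa^3+8\kappa p^2-4p^3+5\kappa s^2+s^3$. Therefore
\begin{equation}
3\kappa w^2-P=5\kappa^3-7\kappa^2p-\kappa p^2+3p^3=(\kappa-p)^2(5\kappa+3p)\geq0.
\end{equation}
As $\cot\theta\geq0$, this proves (\ref{eq:JS}).

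Now apply Lemma \ref{lem:intest} with $\alpha=\frac13$. By (\ref{eq:JS}), the boundary integrand is at least $f^2(1-\chi_\epsilon)\kappa\cot\theta\geq0$. Using (\ref{eq:limits}), we obtain
\begin{equation}
\liminf_{\epsilon\to0}\left(-Q(w_\epsilon^{1/3})-\int_Mw_\epsilon^{2/3}\right)\geq\frac23\int_M|A|^2w^{2/3}>0.
\end{equation}
Hence $\lambda_1(M)<-3-1$.
\end{proof}

The third test function needs no sign condition, but restricts the angle.

\begin{lemma}
\label{lem:steep}
Let $n=3$. Suppose that $M$ is not totally geodesic and that $0\leq\cos\theta\leq\frac13$. Then $\lambda_1(M)\leq-\frac92$.
\end{lemma}
\begin{proof}
Take $a=0$ and $\alpha=\frac12$, so that $B=A$ and $f^2=w_\epsilon=\sqrt{|A|^2+\epsilon}$ is smooth. On $\pr M$, minimality gives
\begin{equation}
\kappa_1^2+\kappa_2^2=|A|^2-\kappa^2,\qquad\kappa_1^3+\kappa_2^3=-\kappa\left(\tfrac32|A|^2-2\kappa^2\right).
\end{equation}
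So by Lemma \ref{lem:bdryA},
\begin{equation}
\langle A,\nabla_\eta A\rangle=\kappa\cot\theta\left(\tfrac72|A|^2-3\kappa^2\right).
\end{equation}
The boundary integrand in (\ref{eq:intest}) is thus
\begin{equation}
f^2\kappa\cot\theta\left(1-\frac{7|A|^2-6\kappa^2}{4w_\epsilon^2}\right)\geq-f^2|\kappa|\cot\theta,
\end{equation}
where we have used that the fraction lies in $[0,\frac74]$.

Set $K=\cos\theta/\sin^2\theta$, and note that $0\leq K\leq\frac38$. We apply Lemma \ref{lem:trace} with $\varphi=f^2$, for which $\nabla\varphi=f^2X_\epsilon$. Together with Lemma \ref{lem:intest} this yields
\begin{equation}
\label{eq:absorb}
-Q(f)\geq\int_Mf^2\left(\tfrac32\chi_\epsilon+\left(\tfrac12-K|v|\right)|A|^2+\tfrac1{12}|X_\epsilon|^2-K|X_\epsilon||\nabla v|\right).
\end{equation}
Since $A$ is trace-free, the square of each principal curvature is at most $\frac23|A|^2$. So (\ref{eq:first}) gives $|\nabla v|^2\leq\frac23(1-v^2)|A|^2$, and by Young's inequality
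\begin{equation}
K|X_\epsilon||\nabla v|\leq\tfrac1{12}|X_\epsilon|^2+2K^2(1-v^2)|A|^2.
\end{equation}
Finally,
\begin{equation}
K|v|+2K^2(1-v^2)\leq\frac18+2K^2\leq\frac{13}{32}<\frac12.
\end{equation}
Therefore (\ref{eq:absorb}) gives $-Q(f)\geq\frac32\int_Mf^2\chi_\epsilon$. Letting $\epsilon\to0$ and using (\ref{eq:limits}), we conclude that $\lambda_1(M)\leq-3-\frac32$.
\end{proof}

These three estimates cover every case of Theorem \ref{thm:mainintro}, which we restate.

\begin{theorem}
\label{thm:main}
Let $M^3$ be a capillary minimal hypersurface in $\Sph^4_+$, with any contact angle. If $M$ is not totally geodesic, then $\lambda_1(M)<-4$ and the cone $C(M)\subset\R^5_+$ is unstable.
\end{theorem}
\begin{proof}
Recall that we have arranged $\cos\theta\geq0$. If $\cos\theta\leq\frac13$, then Lemma \ref{lem:steep} gives $\lambda_1(M)\leq-\frac92$.

Suppose then that $\cos\theta>\frac13$. If $v<\cos\theta$ somewhere, Theorem \ref{thm:tiltintro} gives
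\begin{equation}
\lambda_1(M)<-3(1+\cos\theta)<-4.
\end{equation}
Otherwise $v$ attains its minimum at every point of $\pr M$, so $\pr_\eta v\leq0$ there. By (\ref{eq:bdry}) this means that $\kappa\geq0$, and Lemma \ref{lem:signed} gives $\lambda_1(M)<-4$.

In each case the inequality (\ref{eq:conestable}) fails, so $C(M)$ is unstable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:regularity}]
We verify the hypothesis of Proposition \ref{prop:reduction} with $k=5$. Only the case $j=5$ remains to be checked.

Consider a minimising cone in $\R^5_+$ whose free surface is nonempty and regular away from the origin. Its link is a compact embedded minimal hypersurface in $\Sph^4_+$. No component is closed, since on such a component $z$ would be a positive solution of $\Lap z=-3z$. So each component is a capillary minimal hypersurface, and the cone over it is stable. By Theorem \ref{thm:main}, each of these cones is a half-hyperplane.

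The boundaries of these half-hyperplanes are $3$-dimensional subspaces of $\pr\R^5_+=\R^4$, so any two of them would meet away from the origin. Since the link is embedded, it has just one component. The free surface is therefore a half-hyperplane, and Proposition \ref{prop:reduction} applies. When $N=6$ the singular set is compact and discrete, hence finite.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP}
H.~Brezis and A.~C. Ponce.
Kato's inequality up to the boundary.
\textit{Commun. Contemp. Math.}, 10:1217--1241, 2008.

\bibitem{CEL}
O.~Chodosh, N.~Edelen, and C.~Li.
Improved regularity for minimizing capillary hypersurfaces.
\textit{Ars Inven. Anal.}, 2025. arXiv:2401.08028.

\bibitem{DPM}
G.~De~Philippis and F.~Maggi.
Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law.
\textit{Arch. Ration. Mech. Anal.}, 216:473--568, 2015.

\bibitem{EH}
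K.~Ecker and G.~Huisken.
A Bernstein result for minimal graphs of controlled growth.
\textit{J. Differential Geom.}, 31:397--400, 1990.

\bibitem{FTW}
B.~Firester, R.~Tsiamis, and Y.~Wang.
Area-minimizing capillary cones.
arXiv:2601.18794, 2026.

\bibitem{JS}
D.~Jerison and O.~Savin.
Some remarks on stability of cones for the one-phase free boundary problem.
\textit{Geom. Funct. Anal.}, 25:1240--1257, 2015.

\bibitem{LZZ}
C.~Li, X.~Zhou, and J.~J. Zhu.
Min-max theory for capillary surfaces.
\textit{J. Reine Angew. Math.}, 818:215--262, 2025.

\bibitem{LLX}
J.~Li, C.~Lu, and C.~Xia.
Stable capillary minimal hypersurfaces in $\R^4_+$.
arXiv:2609.24251, 2026.

\bibitem{openai}
OpenAI.
The critical dimension for one-phase Bernoulli minimizers.
Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{PTV}
A.~Pacati, G.~Tortone, and B.~Velichkov.
Some remarks on singular capillary cones with free boundary.
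arXiv:2502.07697, 2025.

\bibitem{RS}
A.~Ros and R.~Souam.
On stability of capillary surfaces in a ball.
\textit{Pacific J. Math.}, 178:345--361, 1997.

\bibitem{SSY}
R.~Schoen, L.~Simon, and S.-T. Yau.
Curvature estimates for minimal hypersurfaces.
\textit{Acta Math.}, 134:275--288, 1975.

\bibitem{simons}
J.~Simons.
Minimal varieties in Riemannian manifolds.
\textit{Ann. of Math. (2)}, 88:62--105, 1968.

\bibitem{taylor}
J.~E. Taylor.
Boundary regularity for solutions to various capillarity and free boundary problems.
\textit{Comm. Partial Differential Equations}, 2:323--357, 1977.

\bibitem{WZ}
G.~Wang and X.~Zhang.
Regularity of stable capillary minimal hypersurfaces.
arXiv:2605.20964, 2026.

\bibitem{zhu}
J.~J. Zhu.
First stability eigenvalue of singular minimal hypersurfaces in spheres.
\textit{Calc. Var. Partial Differential Equations}, 57, Paper No.~130, 2018.

\end{thebibliography}

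\end{document}
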